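\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Minimal orbits and the length spectrum]
{Minimal orbits and the length spectrum in E.~Hopf rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

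\begin{abstract}
We compute the measure of the set of minimal orbits for twist maps, convex billiards and geodesic flows on the two-torus. It is given by the absolutely continuous part of the second derivative of Mather's $\beta$-function, and this derivative has no singular continuous part. For geodesic flows we deduce an effective E.~Hopf theorem with optimal threshold exponent. We then prove that for a smooth, not necessarily analytic, metric close to a flat one, the square of the stable norm extends holomorphically from the Diophantine directions. The extension vanishes exactly at the conformal modulus, and its derivative there is $2i$ times the area. So the lengths of the shortest closed geodesics in a cone of directions determine the area and the conformal class, and decide whether the metric is flat.
\end{abstract}

\maketitle

\section{Introduction and the results}

A Riemannian torus whose geodesics are all minimal is flat, by the theorems of E.~Hopf \cite{H} and Burago--Ivanov \cite{BI}. A convex billiard table with the same property is a disc \cite{B1}. Bialy \cite{B2} made this rigidity effective for billiards and conformally flat tori, by bounding from below the portion of the phase space that is free of minimal orbits; see also \cite{BT}.

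In this paper we treat two questions in two degrees of freedom. What is the exact value of this portion? And does rigidity need all the orbits, or can it be detected in a small range of directions? Both answers are given in terms of the marked length spectrum.

\begin{definition}
A geodesic is \emph{minimal} if its lift to the universal cover minimizes length between any two of its points. Given a generating function $h$, a configuration $(x_j)$ is \emph{minimal} if each finite segment minimizes $\sum h(x_j,x_{j+1})$ with its ends fixed. We write $\M$ for the union of the corresponding orbits in the phase space $\Omega$, and $\mu$ for the invariant measure. When $\mu(\Omega)$ is finite we put
$$\delta=1-\mu(\M)/\mu(\Omega).$$
\end{definition}

Note that \cite{B2} works with the larger set of \emph{locally} minimal orbits. The bounds of \cite{B2} hold for our $\delta$, but our statements concern globally minimal orbits only.

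We consider three systems. Each has a generating function $h$ and an interval $I$ of rotation numbers.

(a) An exact twist map of the cylinder, with $h\in C^2(\R^2)$ and $\sup h_{12}<0$. Here $I=\R$.

(b) The billiard in a smooth strictly convex curve of length $L$ in the Euclidean plane, the open hemisphere or the hyperbolic plane. Here $x$ is arclength divided by $L$, the function $-h$ is the length of the chord, and $I=(0,1)$.

(c) The geodesic flow of a smooth metric $g=f|dz|^2$ on $\T^2=\C/(\Z+\tau\Z)$, where $\im\tau>0$. Every metric on the two-torus has this form. Let $\gamma$, with $\gamma(x+1)=\gamma(x)-1$, be the lift of a shortest closed geodesic in its class. Following Bangert \cite{Ba1}, put $h(x,y)=\dist(\gamma(x),\gamma(y)+\tau)$ and $I=\R$.

In each case a minimal configuration defines a point $(x_0 \bmod 1,\,p)$ of the cylinder, where $p=h_2(x_{-1},x_0)=-h_1(x_0,x_1)$. By area we mean $dx\,dp$.

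Let $\beta(\omega)$ be the mean action of the minimal configurations with rotation number $\omega$. This convex function encodes the marked length spectrum. We write $\beta''$ for its pointwise second derivative, which exists almost everywhere, and $d\beta'$ for the distributional one. For irrational $\omega$ the minimal configurations are orbits of a circle homeomorphism $\phi_\omega$. Its unique invariant probability measure $m_\omega$ is the Mather measure.

\begin{theorem}\label{t1}
The following hold for each of the systems (a), (b), (c).

1. The measure $d\beta'$ is the sum of $\beta''d\omega$ and of atoms at rational points. It has no singular continuous part.

2. For every Borel set $E\subset I$, the minimal orbits with rotation number in $E$ fill the area
\begin{equation}\label{area}
\int_E\beta''(\omega)\,d\omega .
\end{equation}

3. For almost every $\omega$ with $\beta''(\omega)>0$, the Mather measure has a density $\rho\in L^3$, and
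\begin{equation}\label{second}
\frac1{\beta''(\omega)}=\int\frac{\rho(x)\,\rho(\phi_\omega x)}{|h_{12}(x,\phi_\omega x)|}\,dm_\omega(x).
\end{equation}
\end{theorem}

\begin{example}
For billiards $\mu(\Omega)=2L$, and $\beta'$ increases from $-L$ to $L$. Hence in all three geometries
$$\delta=\frac1{2L}\sum_{\omega\in\mathbf{Q}\cap(0,1)}\bigl(\beta'(\omega+)-\beta'(\omega-)\bigr).$$
In particular $\delta$ is an invariant of the marked length spectrum.
\end{example}

\begin{remark}
The picture of a cylinder divided into resonances and Aubry--Mather sets, with the areas of the resonances given by differences of actions, is due to MacKay, Meiss and Percival \cite{MMP}; see also Chen \cite{Ch}. Theorem \ref{t1} describes what the resonances leave over, for an arbitrary twist map. It shows that Aubry's devil's staircase \cite{Au}, the inverse function of $\beta'$, is complete exactly when $\M$ has zero area. This happens whenever almost all Mather measures are singular. No hyperbolicity is needed.
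\end{remark}

We turn to geodesic flows. Let $\av{\cdot}$ be the mean value with respect to the flat measure, so that the area of $g$ is $A=\av f\im\tau$. Let $\|\xi\|=\lim_{t\to\infty}\dist(0,t\xi)/t$ be the stable norm. For a lattice vector $\xi$ it is the length of the shortest closed geodesic in the class $\xi$. We have $\beta(\omega)=\|\tau-\omega\|$.

\begin{theorem}\label{t2}
Let $\av f=1$ and put $n(t)=\|e^{it}\|$.

1. With the sum taken over the directions of lattice vectors,
\begin{equation}\label{exact}
2\pi\delta=\int_0^{2\pi}(1-n^2+n'^2)\,dt+\sum_t n(t)\bigl(n'(t+)-n'(t-)\bigr).
\end{equation}
In particular $\delta\ge1-\av{\sqrt f}^2$.

2. For almost every $t$ one has $n^3(n+n'')\le1$. If equality holds on a set of positive measure, then $g$ is flat.

3. For every $\theta>1/2$ there is an integer $k$ such that
$$\delta\ge c\,\|f-1\|_{L^2}^{\theta},$$
where $c>0$ depends only on $\theta$, $\tau$ and an upper bound for $\|f\|_{C^k}$.
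\end{theorem}

\begin{example}
Let $\tau=i$ and $f=1+\varepsilon\cos(2\pi\re z)$. The Clairaut integral shows that $\delta$ is of order $\sqrt\varepsilon$. So item 3 fails for every $\theta<1/2$. The bound of \cite{B2} is of order $\varepsilon$ here.
\end{example}

\begin{remark}
Items 1 and 2 involve no bound on the curvature. The variance $1-\av{\sqrt f}^2$ also appears as the defect in Loewner's inequality \cite{HKK}. Item 2 is a version of E.~Hopf's theorem that uses only a positive measure set of directions.
\end{remark}

Our main result says that near a flat metric such a set of directions controls the global geometry. For $R\ge2$ let
$$D_R=\{\omega\in[-R,R]:\ |q\omega-p|\ge R^{-1}q^{-2}\ \text{ for all integers } p \text{ and } q\ge1\}.$$
The union of these sets has full measure in $\R$. Put
$$C(\omega_0)=\{\omega\in\C:\ |\omega-\omega_0|<3R^2\im\omega,\ |\omega|<2R\},\qquad
\DD_R=\bigcup_{\omega_0\in D_R}C(\omega_0).$$
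We assume that $R$ is large enough for $D_R$ to have positive measure.

\begin{theorem}\label{t3}
There is an integer $k$, and for every $R$ a number $\varepsilon>0$, with the following property. Suppose that
$$|\tau|\le R,\qquad \im\tau\ge1/R,\qquad \|f/\av f-1\|_{C^k}\le\varepsilon .$$
Then there is a function $Z$, holomorphic in $\DD_R$ and continuous on its closure, such that
$$Z(\omega)=\|\tau-\omega\|^2\qquad\text{for all }\omega\in D_R .$$
The only zero of $Z$ in $\DD_R$ is the modulus $\tau$, and
$$Z'(\tau)=2iA .$$
\end{theorem}

\begin{corollary}\label{cor}
Let $g$ and $\tilde g$ satisfy the assumptions of Theorem \ref{t3}. Suppose that $\beta=\tilde\beta$ on a subset of $D_R$ of positive measure.

1. The metrics have the same modulus and the same area, and $\beta=\tilde\beta$ on all of $D_R$.

2. If $\tilde g$ is flat, then $g$ is flat.

3. If the whole marked length spectra coincide, then $\delta=\tilde\delta$.
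\end{corollary}

\begin{remark}
The cone of directions can be as narrow as we like, at the price of a larger $R$ and a smaller $\varepsilon$. Bangert \cite{Ba2} proved that a two-torus is flat if its stable norm is Euclidean in \emph{all} directions. The corollary is false for Finsler metrics, since a norm can be changed outside a cone. Item 1 also needs some smallness assumption: the top of a big bump is avoided by all minimal geodesics \cite{Ba1}, so the area can be increased there without changing $\beta$.
\end{remark}

\begin{remark}
The closest predecessors of Theorem \ref{t3} are \cite{CMS} and \cite{CMSS}. There the KAM curves and the $\beta$-function of \emph{analytic} standard-like maps are continued to complex rotation numbers, and uniqueness from sets of positive measure is deduced. Here the metric is only smooth. The continuation exists because the eikonal equation is elliptic along complex solutions, and it reaches a point where the conformal class and the area can be read off. Complex solutions of this equation were studied in \cite{MT}. They can be viewed as holomorphic curves in the transport twistor space of \cite{BLP}.
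\end{remark}

Our methods are two-dimensional and do not address the question of \cite{B2} about the Burago--Ivanov theorem in higher dimensions. Theorem \ref{t1} is proved in Section 2 and Theorem \ref{t2} in Section 3. Sections 4 and 5 contain the proofs of Theorem \ref{t3} and Corollary \ref{cor}.

\section{The formula for twist maps and billiards}

We use the following standard facts of Aubry--Mather theory; see \cite{Ba1,Ba2,Ma,MF}. In case (b), extend $h$ to $\R^2$ by $t+t^2$, where $t$ is the distance from $y-x$ to $[0,1]$.

(F1) The function $h$ is locally Lipschitz and $h(x+1,y+1)=h(x,y)$. For $y<y'$ the difference $h(x,y')-h(x,y)$ strictly decreases in $x$. Near each pair of consecutive points of a minimal configuration with rotation number in $I$, the function $h$ is $C^2$ and $b=-h_{12}>0$. In case (c) the reason is that a minimal geodesic has no cut points and crosses $\gamma$ transversally.

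(F2) Two different minimal rays $(x_j)_{j\le0}$ with the same end $x_0$ neither meet nor cross elsewhere.

(F3) The minimal orbits with a given rotation number meet each vertical line of the cylinder in at most two points. For irrational $\omega$ the distribution function $F_\omega$ of $m_\omega$, normalized by $F_\omega(0)=0$, is continuous and satisfies
$$F_\omega(x+1)=F_\omega(x)+1,\qquad F_\omega(\phi_\omega x)=F_\omega(x)+\omega.$$

(F4) The function $\beta$ is strictly convex, and is differentiable at irrational points. So its Legendre transform $\alpha$ is $C^1$ on the open interval $J$ of slopes of $\beta|_I$. Put $\omega(c)=\alpha'(c)$. The image of $dc$ under this map is $d\beta'$.

(F5) For $c\in J$ there is a Lipschitz function $S_c$, a weak KAM solution, with $S_c(0)=0$ and $S_c(x+1)=S_c(x)+c$, such that
$$e_c(x,y):=S_c(x)+h(x,y)+\alpha(c)-S_c(y)\ge0 .$$
Every $y$ has a \emph{$c$-predecessor}, that is, a point $x$ with $e_c(x,y)=0$. The distance $|y-x|$ is bounded locally uniformly in $c$. Successive predecessors form a minimal ray with mean step $\omega(c)$. If $\omega=\omega(c)$ is irrational, then $e_c(x,\phi_\omega x)=0$ on $\supp m_\omega$.

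Let $\CC$ be the set of $c\in J$ with irrational $\omega(c)$. By (F4), $\omega(c)$ is strictly increasing on $\CC$, and each point of $\CC$ is a limit of points of $\CC$ from both sides.

The idea is to compute the measure $\partial_c\partial_xS_c(x)$ in the two orders of differentiation. We begin with its positivity. For twist maps this ordering of weak KAM solutions is known; see \cite{AZ}.

\begin{lemma}\label{order}
Let $c_1<c_2$ belong to $\CC$. Then $S_{c_2}-S_{c_1}$ is nondecreasing. Moreover, suppose that a minimal ray ending with $x,y$ has mean step in $(\omega(c_1),\omega(c_2))$. Then
$$S_{c_1}'(y)\le h_2(x,y)\le S_{c_2}'(y)$$
whenever the three derivatives exist.
\end{lemma}

\begin{proof}
By (F2), of two minimal rays ending at $y$, the one with the larger mean step lies to the left of the other. Let $x^1$ be a $c_1$-predecessor of $y$. By compactness, if $y'>y$ is close to $y$, then any $c_2$-predecessor $x^2$ of $y'$ satisfies $x^2<x^1$. By (F5) and (F1),
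\begin{align*}
S_{c_1}(y')-S_{c_1}(y)&\le h(x^1,y')-h(x^1,y)\\
&\le h(x^2,y')-h(x^2,y)\le S_{c_2}(y')-S_{c_2}(y).
\end{align*}
Since $S_{c_2}-S_{c_1}$ is continuous, it is nondecreasing. The first two inequalities remain true with $x$ in place of $x^2$, and give $S_{c_1}'(y)\le h_2(x,y)$. The other bound follows in the same way, using $y'<y$.
\end{proof}

It follows that $|S_{c_2}-S_{c_1}|\le|c_2-c_1|$ on $[0,1]$. From now on we use $S_c$ as a solution only for $c\in\CC$. We redefine it for the other $c$, by continuity on the closure of $\CC$ and affinely in $c$ on the complementary intervals. Then
$$\nu=\partial_c\partial_xS_c(x)$$
is a nonnegative measure on $(\R/\Z)\times J$.

For almost every $x$, the derivative $S_c'(x)$ exists for all $c$ in a fixed countable set that is dense both in $J$ and in $\CC$. It extends to a nondecreasing function $\Pi_x(c)$ on $J$. Writing $\nu_x=d\Pi_x$, we have $\nu=\int\nu_x\,dx$. The other order of differentiation gives the following.

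\begin{lemma}\label{disint}
The part of $\nu$ lying over $\CC$ equals $\int_\CC m_{\omega(c)}\,dc$.
\end{lemma}

\begin{proof}
Fix $c\in\CC$ and write $\omega=\omega(c)$. Since $S_c(x)$ is Lipschitz in $c$, it suffices to show that
$$X^{c'}=\frac{S_{c'}-S_c}{c'-c}\longrightarrow F_\omega\qquad\text{as } c'\downarrow c,\ c'\in\CC .$$
The functions $X^{c'}$ are nondecreasing, vanish at $0$, and satisfy $X^{c'}(x+1)=X^{c'}(x)+1$. On $\supp m_\omega$, (F5) gives
$$X^{c'}(\phi_\omega x)-X^{c'}(x)\le\frac{\alpha(c')-\alpha(c)}{c'-c}.$$
By Helly's theorem we need only identify pointwise limits $X$ along sequences. Such a limit satisfies $X\circ\phi_\omega-X\le\omega$ on $\supp m_\omega$. The left side has integral $\omega$, because $X(x)-x$ is periodic. So equality holds $m_\omega$-almost everywhere.

By ergodicity $X-F_\omega$ is constant on a set of full measure. The values of $F_\omega$ on this set are dense, so monotonicity forces $X-F_\omega$ to be constant everywhere. It vanishes at $0$.
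\end{proof}

Fix $c\in\CC$ again. A point $y\in\supp m_\omega$ has exactly one $c$-predecessor, namely $\phi_\omega^{-1}y$; to see this, apply (F2) to rays ending at $\phi_\omega y$. For $c'\in\CC$ let $x'$ be the smallest $c'$-predecessor of $y$. As $c'\to c$ we have $S_{c'}\to S_c$, and hence $x'-\phi_\omega^{-1}y\to0$ uniformly on $\supp m_\omega$. So for $c'$ near $c$ we may put
$$p_{c'}(y)=h_2(x',y),\qquad y\in\supp m_\omega .$$
By Lemma \ref{order}, wherever $\Pi_y$ is defined,
\begin{equation}\label{sandwich}
\Pi_y(c'-)\le p_{c'}(y)\le\Pi_y(c'+).
\end{equation}
The next lemma is a discrete form of an estimate of Evans and Gomes \cite{EG}.

\begin{lemma}\label{L2}
If $\alpha''(c)$ exists and is finite, then $(p_{c'}-p_c)/(c'-c)$ stays bounded in $L^2(m_\omega)$ as $c'\to c$ in $\CC$.
\end{lemma}

\begin{proof}
Let $y\in\supp m_\omega$. We have $S_{c'}(y+t)-S_{c'}(y)\le h(x',y+t)-h(x',y)$ and $h_1(y,\phi_\omega y)=-p_c(y)$. Therefore
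$$0\le e_{c'}(y+t,\phi_\omega y)\le e_{c'}(y,\phi_\omega y)+(p_{c'}(y)-p_c(y))\,t+Ct^2$$
for $|t|\le t_0$, where $C$ and $t_0$ do not depend on $y$ or $c'$. Since $p_{c'}-p_c$ is uniformly small, we can minimize in $t$ and get $(p_{c'}-p_c)^2\le4Ce_{c'}(y,\phi_\omega y)$. Finally,
$$\int e_{c'}(y,\phi_\omega y)\,dm_\omega=\alpha(c')-\alpha(c)-(c'-c)\omega=O(|c'-c|^2).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
\emph{Absolute continuity.} Almost every $c\in\CC$ is a density point of $\CC$ at which $\alpha''$ is finite. For such $c$ choose $r_j\to0$ with $c\pm r_j\in\CC$. Then Lemmas \ref{disint} and \ref{L2}, the bound (\ref{sandwich}) and Fatou's lemma show that
$$\liminf_{r\to0}\ r^{-1}\nu_x\bigl((c-r,c+r)\bigr)<\infty$$
for $\nu$-almost every $(x,c)$ with $c\in\CC$. The singular part of $\nu_x$ is carried by the points where this ratio tends to infinity. So $\nu_x$ is absolutely continuous on $\CC$ for almost every $x$.

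Comparing with Lemma \ref{disint}, we find that for almost every $c\in\CC$
\begin{equation}\label{rho}
m_{\omega(c)}=\rho_c\,dx,\qquad\text{where }\rho_c(x)=\Pi_x'(c).
\end{equation}
By (\ref{sandwich}), the quotients in Lemma \ref{L2} converge to $\rho_c$ almost everywhere, and therefore weakly in $L^2(m_\omega)$. In particular $\int\rho_c^3\,dx<\infty$.

\emph{The second derivative.} By Lusin's theorem, for almost every $c\in\CC$ there is a sequence of points $c'\neq c$ of $\CC$, tending to $c$ and satisfying (\ref{rho}), along which $\rho_{c'}\to\rho_c$ in $L^3$. Write $\omega'=\omega(c')$. For $y\in\supp m_\omega$ let $x=\phi_\omega^{-1}y$, and let $x'$ be as above.

By (F1), two zeros of $e_{c'}$ cannot be oppositely ordered. Thus $(x'-u)(y-\phi_{\omega'}u)\ge0$ for all $u\in\supp m_{\omega'}$. As $F_{\omega'}$ maps this support onto $\R$, we get $F_{\omega'}(y)-F_{\omega'}(x')=\omega'$. On the other hand, $F_{\omega'}(y)-F_{\omega'}(x)$ has mean $\omega$ with respect to $m_\omega$. Hence
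$$\frac{\omega'-\omega}{c'-c}=\int\frac{F_{\omega'}(x)-F_{\omega'}(x')}{x-x'}\cdot\frac{x-x'}{c'-c}\;dm_\omega .$$

The first factor is an average of $\rho_{c'}$ over a short interval ending at $x$. By the Hardy--Littlewood maximal inequality it tends to $\rho_c(x)$ in $L^3(\supp m_\omega,dx)$. By H\"older's inequality it then converges in $L^2(m_\omega)$. For the second factor, note that
$$p_{c'}(y)-p_c(y)=(b(x,y)+o(1))(x-x')$$
uniformly. So this factor tends weakly in $L^2(m_\omega)$ to $\rho_c(y)/b(x,y)$. We conclude that for almost every $c\in\CC$
\begin{equation}\label{alpha}
\alpha''(c)=\int\frac{\rho_c(x)\rho_c(\phi_\omega x)}{b(x,\phi_\omega x)}\,dm_\omega>0 .
\end{equation}

A monotone function whose derivative is positive on a set of positive measure cannot map that set into a null set. So the image of $dc|_\CC$ under $\omega(c)$ is absolutely continuous. This image is the restriction of $d\beta'$ to the irrationals, which proves item 1. Item 3 follows from (\ref{rho}) and (\ref{alpha}).

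\emph{The area.} Let $a(E)$ be the area in item 2. For $c_1<c_2$ in $\CC$, Lemma \ref{order} gives
$$a\bigl((\omega(c_1),\omega(c_2))\bigr)\le\int_0^1(S_{c_2}'-S_{c_1}')\,dx=c_2-c_1.$$
So $a\le d\beta'$. By (F3) the measure $a$ has no atoms, and hence $a\le\beta''d\omega$.

Conversely, let $E_x$ be the set of $c\in\CC$ such that $\omega(c)\in E$, $x\in\supp m_{\omega(c)}$, and $\Pi_x'(c)$ exists. For $c\in E_x$, the point $(x,\Pi_x(c))=(x,p_c(x))$ lies on a minimal orbit with rotation number in $E$. Therefore
$$a(E)\ge\int_0^1|\Pi_x(E_x)|\,dx\ge\int_0^1\!\!\int_{E_x}\rho_c(x)\,dc\,dx
=|\CC\cap\omega^{-1}(E)|=\int_E\beta''d\omega .\qedhere$$
\end{proof}

\section{Proof of the estimates for geodesic flows}

We now prove Theorem \ref{t2}. Here $\av f=1$, so $A=\im\tau$.

\subsection*{The identity}
The Liouville measure is the product of the area $dx\,dp$ on the section over $\gamma$ and of time. The return time along a minimal geodesic is $h$, and its average along the orbit is $\beta(\omega)$. Minimal geodesics with asymptotic direction $\pm1$ form a null set, by (F3) applied to another basis of the lattice. Counting both orientations, we get from (\ref{area})
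\begin{equation}\label{liouville}
\mu(\M)=2\int_\R\beta\beta''\,d\omega,\qquad\mu(\Omega)=2\pi A .
\end{equation}
Put $t=\arg(\tau-\omega)$. Then
\begin{equation}\label{change}
\beta=|\tau-\omega|\,n,\qquad \frac{dt}{d\omega}=\frac{A}{|\tau-\omega|^2},\qquad
\beta''=\frac{A^2(n+n'')}{|\tau-\omega|^3}.
\end{equation}
So (\ref{liouville}) becomes
$$2\pi(1-\delta)=\int_0^{2\pi}n(n+n'')\,dt .$$
By Theorem \ref{t1}, the measure $dn'$ is the sum of $n''dt$ and of the jumps in the lattice directions. Since $\int n\,dn'=-\int n'^2dt$, we obtain (\ref{exact}).

Averaging the lengths of all translates of a straight segment gives
\begin{equation}\label{loewner}
n\le\av{\sqrt f}\le1.
\end{equation}
This completes the proof of item 1.

\subsection*{The pointwise inequality}
By (\ref{change}) we have to show that $\beta^3\beta''\le A^2$. We may take $\omega$ as in item 3 of Theorem \ref{t1}. For $x\in\supp m_\omega\cap[0,1)$ consider the geodesic segment from $\gamma(x)$ to $\gamma(\phi_\omega x)+\tau$, of length $\ell(x)$. The interiors of these segments are pairwise disjoint in $\T^2$.

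For $m_\omega$-almost every $x$, the function $F_\omega$ has a positive derivative at $x$ and at $\phi_\omega x$. At such $x$ the family of segments is differentiable with respect to the parameter $F_\omega(x)$. Let $w_x(s)$ be the normal component of the resulting Jacobi field. It has the same sign, say positive, at both ends. It is then positive throughout, since there are no conjugate points. The area formula gives
$$\iint w_x\,ds\,dm_\omega\le A .$$

The Jacobi field with initial data $(0,1)$ takes the value $w_x(0)w_x(\ell)\int_0^\ell w_x^{-2}ds$ at $s=\ell$. So the formula for the mixed derivative of the distance function reads
$$\frac{b(x,\phi_\omega x)}{\rho(x)\rho(\phi_\omega x)}=\Bigl(\int_0^\ell w_x^{-2}\,ds\Bigr)^{-1}.$$
Thus (\ref{second}) says that $1/\beta''=\iint w_x^{-2}\,ds\,dm_\omega$. We apply H\"older's inequality, in the spirit of Croke \cite{Cr}:
$$\beta=\iint ds\,dm_\omega\le\Bigl(\iint w_x\Bigr)^{2/3}\Bigl(\iint w_x^{-2}\Bigr)^{1/3}\le A^{2/3}(\beta'')^{-1/3}.$$
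In the case of equality, almost all $w_x$ are constant, and the corresponding segments cover almost all of $\T^2$. The Jacobi equation then shows that the curvature vanishes. This proves item 2.

\subsection*{The exponent}
Put $\varepsilon=\av{(f-1)^2}^{1/2}$. By item 1 we have $\delta\ge\varepsilon^2/(4\max f)$, so we may assume that $\varepsilon$ is small and positive. Fix $a\in(0,1/12)$ with $1/2+5a\le\theta$, take $k>2+3/a$, and put $K=\varepsilon^{-a}$. The Fourier coefficients of $f$ satisfy
$$\sum_{|l|>K}|\hat f_l|\le\varepsilon^2,\qquad\sum_{0<|l|\le K}|\hat f_l|\le CK\varepsilon .$$
In particular $1-CK\varepsilon\le n\le1$. Item 2 now gives $n''\le CK\varepsilon$ almost everywhere, and by (\ref{exact}) the jumps of $n'$ sum to at most $C\delta$. Since $n$ is periodic,
\begin{equation}\label{lip}
\sup|n'|\le C(K\varepsilon+\delta).
\end{equation}

There is $l_0$ with $0<|l_0|\le K$ and $|\hat f_{l_0}|\ge c\varepsilon/K$. Let $t_0$ be a direction orthogonal to $l_0$. The averages of $f$ over the closed straight lines of this direction form a function with mean $1$, and $\hat f_{l_0}$ is one of its Fourier coefficients. So one of these averages is at most $1-|\hat f_{l_0}|$. Hence
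$$n(t_0)\le1-c\varepsilon/K .$$

Now put $s=K^4\sqrt\varepsilon$ and $v=e^{i(t_0+s)}$. Non-parallel vectors of the dual lattice of length at most $K$ make an angle of at least $cK^{-2}$, which is much larger than $s$. So $|l\cdot v|\ge cs|l|$ for $0<|l|\le K$. Let $u$ be a trigonometric polynomial such that $2\partial_vu$ is the sum of the harmonics of $f$ with $0<|l|\le K$, and such that $u$ has no other harmonics. Then $|\nabla u|\le CK\varepsilon/s$, and
$$|v+\nabla u|^2\le f+\varepsilon^2+C\varepsilon K^{-6}.$$
Integrating the closed form $v+\nabla u$ along curves gives $n(t_0+s)\ge1-C\varepsilon K^{-6}$.

Thus $\sup|n'|\ge c\varepsilon/(Ks)=c\sqrt\varepsilon K^{-5}$. This is much larger than $K\varepsilon$, so (\ref{lip}) yields $\delta\ge c\varepsilon^{1/2+5a}$. Theorem \ref{t2} is proved.

\section{Complex solutions of the eikonal equation}

We begin the proof of Theorem \ref{t3}. By scaling we assume $\av f=1$. In this section and the next, constants depend only on $R$, and $\eta>0$ is chosen small depending on them.

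\subsection*{The equation}
We look for closed complex one-forms
$$p\,dz+\frac fp\,d\bar z .$$
When $|p|^2=f$, such a form is real and has $g$-norm $2$, so its graph is an invariant torus of the geodesic flow. We call $p$ \emph{elliptic} if $|p|^2>f$ everywhere.

Let $B$ be the Fourier multiplier on $\T^2$ defined by $B(u_{\bar z})=u_z$ and $B1=0$. It has norm $1$ in $L^2$ and commutes with derivatives. The form is closed and has $\av p=P$ if and only if
\begin{equation}\label{eik}
p=P+B(f/p).
\end{equation}
For each $P$ there is at most one continuous elliptic solution. Indeed, two solutions satisfy
$$\|p-\tilde p\|_{L^2}\le\max|f/(p\tilde p)|\cdot\|p-\tilde p\|_{L^2}.$$
When the elliptic solution exists we put
$$Q(P)=\av{f/p}.$$
This function is odd. We shall show that it is holomorphic in a region joining $P=\infty$ to the real invariant tori.

We solve (\ref{eik}) in the Sobolev space $H^2(\T^2)$, which is an algebra embedded in $C^0$. Suppose that $|a|\le1-d$ and $\|a\|_{C^2}\le C$. Then the operator $\mathcal L_av=v+B(av)$ is invertible in $L^2$, with inverse of norm at most $1/d$. Taking difference quotients of the equation $\mathcal L_av=w$ twice gives
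\begin{equation}\label{inverse}
\|\mathcal L_a^{-1}\|_{H^2\to H^2}\le Cd^{-3}.
\end{equation}
Given an approximate solution $p_*$, put $a=f/p_*^2$. For $p=p_*+v$, equation (\ref{eik}) becomes
\begin{equation}\label{fixed}
v=\mathcal L_a^{-1}\Bigl(P+B(f/p_*)-p_*+B\frac{av^2}{p_*+v}\Bigr).
\end{equation}

\subsection*{Large $P$}
Let $\|f-1\|_{C^2}\le\eta$ and $|P|>3$. Take $p_*=P$. The right side of (\ref{fixed}) is a contraction of a ball of radius $C\eta/|P|$ in $H^2$, and it depends holomorphically on $P$. So $Q$ is holomorphic for $|P|>3$, and
\begin{equation}\label{large}
Q(P)=P^{-1}+O(\eta|P|^{-3}).
\end{equation}

\subsection*{Near a real torus}
We use the finitely differentiable KAM theorem \cite{Po,Sa} for the nondegenerate Hamiltonian of the flat metric. After rescaling the momenta it gives the following.

\emph{There is $k$ such that for all $R$ and $\eta$ there is $\varepsilon>0$ with this property. Let $\tau$ be as in Theorem \ref{t3}, let $\|f-1\|_{C^k}\le\varepsilon$, and let $\omega_0\in D_R$. Then there are $P_0\in\C$, a real function $u_0$ and a diffeomorphism $\psi$ of $\T^2$ with
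$$\|f-1\|_{C^{50}}+\|u_0\|_{C^{50}}+\|\psi-\mathrm{id}\|_{C^{50}}\le\eta,$$
such that $p_0=P_0+\partial_zu_0$ satisfies $|p_0|^2=f$, and $\psi$ conjugates the unit geodesic field
$$Y=p_0^{-1}\partial_z+\bar p_0^{-1}\partial_{\bar z}$$
to a constant positive multiple of $\tau-\omega_0$.}

Note that $|P_0|=1+O(\eta)$. The closed form $\re(p_0\,dz)$ has $g$-norm $1$ and equals $1$ on $Y$. Therefore
\begin{equation}\label{calib}
\|\tau-\omega_0\|=\re\bigl(P_0(\tau-\omega_0)\bigr).
\end{equation}
Introduce the M\"obius map of the upper half-plane onto the unit disc
$$\lambda(\omega)=\frac{\omega-\tau}{\omega-\bar\tau},\qquad\lambda_0=\lambda(\omega_0).$$

\begin{lemma}\label{cone}
Fix $C_0$, and let $\eta$ be small in terms of $R$ and $C_0$. Then $Q$ is defined and holomorphic on the set of $P=P_0+s$ with
$$|P|<5,\qquad|s|<C_0(|P|-|P_0|).$$
On this set
$$Q(P)=P^{-1}+\kappa(s)+O(\eta|s|^3),$$
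where $\kappa=\sum_{j=0}^5\kappa_js^j$ has coefficients $O(\eta)$, and
$$\kappa_0=\bar P_0-P_0^{-1},\qquad\kappa_1=P_0^{-2}-\lambda_0 .$$
\end{lemma}

\begin{proof}
The ellipticity degenerates only like a power of $|s|$. We compensate for this by solving the equation to high order at $s=0$. We seek $u=\sum_{j=0}^5u_js^j$ and $\kappa$ such that
$$r(s)=u_{\bar z}+\kappa-\frac f{P+u_z}+\frac1P$$
vanishes to order $6$ at $s=0$. We have $r(0)=0$ by the choice of $u_0$ and $\kappa_0$. For $j\ge1$ the coefficient of $s^j$ vanishes if
\begin{equation}\label{cohom}
\bar p_0\,Yu_j+\kappa_j=G_j .
\end{equation}
Here $G_j$ is a rational expression in $f$, $P_0$ and the $\partial_zu_i$ with $i<j$. Its denominators are powers of $P_0$ and $p_0$, and it vanishes when $f=1$ and all these $u_i$ are zero.

Divide (\ref{cohom}) by $\bar p_0$ and change variables by $\psi$. The mean of $1/\bar p_0$ has modulus close to $1$, so there is a unique $\kappa_j$ for which $(G_j-\kappa_j)/\bar p_0$ has zero mean. Since $\omega_0\in D_R$, the equation for $u_j$ is then solved by Fourier series, with a loss of at most five derivatives. By induction $\|u_j\|_{C^4}+|\kappa_j|=O(\eta)$ for $j\le5$.

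For $j=1$, equation (\ref{cohom}) can be written on the universal cover as
$$Y\bigl(z+(\kappa_1-P_0^{-2})\bar z+u_1\bigr)=0 .$$
The orbits of $Y$ have asymptotic direction $\tau-\omega_0$, and $u_1$ is bounded. So
$$(\tau-\omega_0)+(\kappa_1-P_0^{-2})(\bar\tau-\omega_0)=0,$$
which is the formula for $\kappa_1$.

For $1/2<|P|<6$, the function $r$ is holomorphic in $s$ with values in $C^2(\T^2)$, and it is $O(\eta)$. Hence $\|r(s)\|_{C^2}\le C\eta|s|^6$. Put $p_*=P+u_z$. Then
$$P+B(f/p_*)-p_*=-Br .$$
Moreover $p_*=p_0+s+O(\eta|s|)$ and $p_0=P_0+O(\eta)$. So on the given set
$$|p_*|^2-f=2\re(\bar p_0s)+|s|^2+O(\eta|s|)=|P|^2-|P_0|^2+O(\eta|s|)\ge c|s| .$$
Thus (\ref{inverse}) applies with $d=c|s|$.

The constant term in (\ref{fixed}) now has norm $O(\eta|s|^3)$. On a ball of radius $C\eta|s|^3$ in $H^2$, the remaining term has Lipschitz constant $O(\eta)$. So there is a fixed point $v$ in this ball. It is holomorphic in $s$, being a locally uniform limit of holomorphic iterates. The solution $p_*+v$ is elliptic, and
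$$Q=\av{f/p_*}+O(\eta|s|^3)=P^{-1}+\kappa+O(\eta|s|^3).\qedhere$$
\end{proof}

By the uniqueness of elliptic solutions, all these constructions give the same function $Q$ where they overlap.

\section{Continuation of the stable norm}

For a real torus, $\re(P_0\,dz)$ is a point of the unit circle of the dual stable norm. So the graph of $Q$ is a complex continuation of that circle, and the norm itself is recovered by a Legendre transform.

\begin{proof}[Proof of Theorem \ref{t3}]
For $\zeta_0\ne0$ and $a>1$, consider the Stolz region
$$\Sigma_a(\zeta_0)=\{\zeta:\ |\zeta-\zeta_0|<a(|\zeta_0|-|\zeta|)\}.$$
It is convex and contains $0$. Fix $\omega_0\in D_R$. The cone $C(\omega_0)$ contains $\tau$, and $\lambda$ maps it into $\Sigma_a(\lambda_0)$ for some $a=a(R)$.

We use the variable $\zeta=P^{-2}$ and put $\zeta_0=P_0^{-2}$. Since $Q$ is odd, the expressions
$$\chi=-Q'(P),\qquad\Psi=\tfrac14\bigl(Q-PQ'(P)\bigr)^2$$
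are functions of $\zeta$. By (\ref{large}) both are holomorphic at $\zeta=0$, and both have the form $\zeta+O(\zeta^2)$.

Let $\zeta\in\Sigma_{2a}(\zeta_0)$ with $|P|\le4$. Choose the sign of $P$ so that $|P-P_0|\le|P+P_0|$. Then $|s|\le C(|P|-|P_0|)$. For a suitable $C_0=C_0(R)$, Lemma \ref{cone} therefore applies on a disc of radius $c|s|$ around $P$. Cauchy's estimates give
$$Q'=-P^{-2}+\kappa_1+O(\eta|s|),\qquad Q''=2P^{-3}+O(\eta).$$
For $|P|\ge4$ we differentiate (\ref{large}) instead. We find that $\chi$ and $\Psi$ are holomorphic on all of $\Sigma_{2a}(\zeta_0)$, with
\begin{equation}\label{der}
\frac{d\chi}{d\zeta}=\frac{P^3Q''}2=1+O(\eta),\qquad
\frac{d\Psi}{d\zeta}=\frac{P^4Q''(Q-PQ')}4=1+O(\eta).
\end{equation}
As $\zeta\to\zeta_0$ in this region,
\begin{equation}\label{lim}
\chi\to\lambda_0,\qquad\Psi\to\tfrac14(\bar P_0+P_0\lambda_0)^2 .
\end{equation}
By (\ref{der}) and convexity, $\chi$ and $\Psi$ are injective.

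The image of $\chi$ contains $\Sigma_a(\lambda_0)$. Indeed, let $w\in\Sigma_a(\lambda_0)$ and put $\zeta_*=w\zeta_0/\lambda_0$. The disc of radius $c|w-\lambda_0|$ around $\zeta_*$ lies in $\Sigma_{2a}(\zeta_0)$. Since $\zeta_0/\lambda_0=1+O(\eta)$, formulas (\ref{der}) and (\ref{lim}) give $\chi(\zeta_*)-w=O(\eta|w-\lambda_0|)$. By Rouch\'e's theorem $\chi$ takes the value $w$ in this disc.

We can therefore define on $C(\omega_0)$ the holomorphic function
$$Z(\omega)=(\omega-\bar\tau)^2\,\Psi\bigl(\chi^{-1}(\lambda(\omega))\bigr).$$
Its derivative is bounded independently of $\omega_0$. By (\ref{lim}) and (\ref{calib}), its limit at the vertex is
$$\tfrac14\bigl(\bar P_0(\bar\tau-\omega_0)+P_0(\tau-\omega_0)\bigr)^2=\|\tau-\omega_0\|^2 .$$
Since $\Psi$ is injective, $Z$ vanishes only at $\tau$. Near this point
$$Z(\omega)=(\omega-\bar\tau)(\omega-\tau)+O(|\omega-\tau|^2),$$
so $Z'(\tau)=2i\im\tau=2iA$.

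The germ of $Z$ at $\tau$ is determined by the germ of $Q$ at infinity, and so does not depend on $\omega_0$. The intersection of any two of the cones is convex and contains $\tau$. Hence the functions constructed on the different cones agree, and define one function on $\DD_R$.

Finally, the cones are convex, uniformly bounded, and contain a common disc. So $\DD_R$ is a star-shaped Lipschitz domain. Having bounded derivative, $Z$ extends continuously to its closure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the Riesz--Privalov uniqueness theorem \cite[Chapter 6]{Pom}. It says that a function holomorphic in a Jordan domain with rectifiable boundary, and continuous on its closure, vanishes identically if it vanishes on a boundary set of positive length. Hence $Z=\tilde Z$. Comparing the zeros, the derivatives there, and the boundary values gives item 1.

Suppose that $\tilde g$ is flat. Rescale both metrics by the same factor so that $\av f=1$. By item 1, $\tilde g=|dz|^2$ on the same torus, and $n(t)=1$ in every direction corresponding to $D_R$. Then (\ref{loewner}) gives $\av{\sqrt f}=1=\av f$, so $f=1$. This proves item 2.

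Item 3 follows from (\ref{liouville}) and the equality of the areas.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} M.-C. Arnaud, M. Zavidovique, Weak K.A.M. solutions and minimizing orbits of twist maps. Trans. Amer. Math. Soc. 376 (2023).

\bibitem{Au} S. Aubry, The twist map, the extended Frenkel--Kontorova model and the devil's staircase. Physica D 7 (1983), 240--258.

\bibitem{Ba1} V. Bangert, Mather sets for twist maps and geodesics on tori. Dynamics Reported 1 (1988), 1--56.

\bibitem{Ba2} V. Bangert, Geodesic rays, Busemann functions and monotone twist maps. Calc. Var. Partial Differential Equations 2 (1994), 49--63.

\bibitem{B1} M. Bialy, Convex billiards and a theorem by E. Hopf. Math. Z. 214 (1993), 147--154.

\bibitem{B2} M. Bialy, Effective bounds in E. Hopf rigidity for billiards and geodesic flows. Comment. Math. Helv. 90 (2015), 139--153.

\bibitem{BT} M. Bialy, D. Tsodikovich, Locally maximizing orbits for the non-standard generating function of convex billiards and applications. arXiv:2203.15552.

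\bibitem{BLP} J. Bohr, T. Lefeuvre, G. P. Paternain, Invariant distributions and the transport twistor space of closed surfaces. arXiv:2301.07391.

\bibitem{BI} D. Burago, S. Ivanov, Riemannian tori without conjugate points are flat. Geom. Funct. Anal. 4 (1994), 259--269.

\bibitem{CMS} C. Carminati, S. Marmi, D. Sauzin, There is only one KAM curve. Nonlinearity 27 (2014), 2035--2062.

\bibitem{CMSS} C. Carminati, S. Marmi, D. Sauzin, A. Sorrentino, On the regularity of Mather's $\beta$-function for standard-like twist maps. Adv. Math. 377 (2021).

\bibitem{Ch} Q. Chen, Area as a devil's staircase in twist maps. Phys. Lett. A 123 (1987), 444--450.

\bibitem{Cr} C. Croke, Volumes of balls in manifolds without conjugate points. Internat. J. Math. 3 (1992), 455--467.

\bibitem{EG} L. C. Evans, D. Gomes, Effective Hamiltonians and averaging for Hamiltonian dynamics I. Arch. Ration. Mech. Anal. 157 (2001), 1--33.

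\bibitem{H} E. Hopf, Closed surfaces without conjugate points. Proc. Nat. Acad. Sci. USA 34 (1948), 47--51.

\bibitem{HKK} C. Horowitz, K. Usadi Katz, M. Katz, Loewner's torus inequality with isosystolic defect. J. Geom. Anal. 19 (2009), 796--808.

\bibitem{MMP} R. S. MacKay, J. D. Meiss, I. C. Percival, Resonances in area-preserving maps. Physica D 27 (1987), 1--20.

\bibitem{MT} R. Magnanini, G. Talenti, On complex-valued solutions to a 2D eikonal equation. Part one: qualitative properties. Contemp. Math. 238 (1999), 203--229.

\bibitem{Ma} J. Mather, Differentiability of the minimal average action as a function of the rotation number. Bol. Soc. Brasil. Mat. 21 (1990), 59--70.

\bibitem{MF} J. Mather, G. Forni, Action minimizing orbits in Hamiltonian systems. Lecture Notes in Math. 1589, Springer, 1994, 92--186.

\bibitem{Pom} Ch. Pommerenke, Boundary Behaviour of Conformal Maps. Springer, 1992.

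\bibitem{Po} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets. Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem{Sa} D. Salamon, The Kolmogorov--Arnold--Moser theorem. Math. Phys. Electron. J. 10 (2004), paper 3.

\end{thebibliography}

\end{document}
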